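\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}

\title{Cup products of degree one classes and virtual domination of tori by arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed congruence hyperbolic $n$-manifold has a congruence cover which maps to the $n$-torus with non-zero degree, except in the trialitarian case, where no such cover exists. The new case is that of skew-Hermitian forms over quaternion division algebras.

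We then show that the congruence covers of any one of these manifolds realize every rational alternating $n$-form, up to a positive factor, as a cup product form. Hence they represent a multiple of every $n$-dimensional homology class of every torus.

The proof uses theta series for quaternionic dual pairs and the Rallis inner product formula for $U(1)\times U(2)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field with a distinguished real place $v_1$. Let $G$ be an anisotropic simply connected group over $F$ such that $G(F_{v_1})\simeq Spin(n,1)$, $n\ge 2$, and $G(F_v)$ is compact at the other real places. A torsion-free congruence subgroup $\Gamma\subset G(F)$ defines a closed oriented hyperbolic manifold
$$M_\Gamma=\Gamma\backslash \HH^n.$$
For $n\neq 3$ every closed arithmetic hyperbolic $n$-manifold shares a finite cover with some $M_\Gamma$.

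The groups $G$ fall into three families.
\begin{itemize}
\item {\sl Type I}: $G$ is the spin group of a quadratic form over $F$.
\item {\sl Type II}: $n=2m-1$ and $G$ is the spin group of a skew-Hermitian form of rank $m$ over a quaternion division algebra.
\item {\sl Trialitarian}: $n=7$ and $G$ is a triality form of $D_4$.
\end{itemize}
In this paper we determine when the fundamental class of some $M_\Gamma$ is detected by a product of classes of degree one, and which cup product forms occur.

\subsection{Virtual domination}
A closed oriented manifold {\sl dominates} another one of the same dimension if it maps to it with non-zero degree. Gaifullin [G] has posed the problem of describing the manifolds whose finite covers dominate all closed oriented $n$-manifolds, or equivalently represent a multiple of every $n$-dimensional homology class of every space. He proved that hyperbolic manifolds commensurable with compact right-angled reflection orbifolds have this property. Those exist only for $n\le 4$. Sun [Sun] proved the property for all closed hyperbolic $3$-manifolds. The covers in these theorems are not required to be congruence covers.

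The first aspherical target to consider is the torus $\T^n$. A manifold dominates it exactly when some product of $n$ rational classes of degree one is non-zero. For type I such a product comes from the method of Millson and Raghunathan [MR]: one intersects $n$ totally geodesic hypersurfaces. The manifolds of type II have no totally geodesic hypersurfaces. To our knowledge, for $n\ge 5$ it was not known whether they have any finite cover dominating $\T^n$.

\subsection{Cup products}
For type II, non-zero classes of degree one were constructed by Li [L], Li and Millson [LM], and Raghunathan and Venkataramana [RV]. Products of theta classes were studied by Bergeron [B]. The closest general result is due to Bergeron and Clozel [BC1]. Using Arthur's classification they showed that two non-zero classes of degrees $i$ and $j$ have a non-zero product after a Hecke translation, provided that
$$i+j\le n/2.$$
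They also showed that all the Betti numbers of some $M_\Gamma$ are positive. In the trialitarian case they proved in [BC2] that $b_1(M_\Gamma)=0$ for every congruence subgroup $\Gamma$.

Our main theorem concerns the top degree.

\begin{Thm}\label{main}
Let $G$ be of type I or II and let $\Gamma_0$ be a torsion-free congruence subgroup. For every $s$ and every class $\zeta\in H_n(\T^s,\Z)$ there exist a congruence subgroup $\Gamma\subset\Gamma_0$, a map $f:M_\Gamma\rightarrow \T^s$ and an integer $c>0$ such that
$$f_*[M_\Gamma]=c\,\zeta.$$
\end{Thm}

In other words, a positive multiple of any alternating $n$-form on $\Z^s$ is the pullback of the cup product form on some $H^1(M_\Gamma,\Z)$. Sullivan [Sul] showed that every alternating $3$-form is the cup product form of some $3$-manifold. Here all the forms appear in the congruence tower of a single manifold.

Together with [BC2], this answers the question about the torus for all the towers above.

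\begin{Thm}\label{classification}
The following conditions on $G$ are equivalent.
\begin{enumerate}
\item Some $M_\Gamma$ dominates $\T^n$.
\item Some $M_\Gamma$ has positive first Betti number.
\item $G$ is not trialitarian.
\end{enumerate}
In particular, every closed oriented non-trialitarian arithmetic hyperbolic manifold of dimension $n\ge 4$ has a finite cover dominating $\T^n$.
\end{Thm}

The proof for type II has two steps. First, a sum of $n-1$ Hermitian lines over the quaternion algebra is a split Hermitian space. This allows us to write the classes dual to certain finite packets of closed geodesics as sums of products of $n-1$ theta one-forms. Second, the period of one more theta one-form over such a packet is expressed by theta lifts from $U(1)$ to $U(2)$. Their norms involve Hecke $L$-functions at $s=1$, where they do not vanish.

The first step adapts an idea used for ball quotients by Bergeron, Millson and Moeglin [BMM] and by Stover and Toledo [ST], where special cycles are expressed through products of one-forms. A non-zero product of theta one-forms in the top degree of a two-dimensional ball quotient is also used in [O].

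\begin{Remark}
We do not prove that manifolds of type II virtually dominate all closed oriented manifolds. We also say nothing about non-congruence covers of trialitarian manifolds, and we give no bound for the integer $c$.
\end{Remark}

Section $2$ fixes the notation and Section $3$ constructs the theta one-forms. Their products are studied in Section $4$. In Section $5$ a top degree product is unfolded to an integral over a torus, which is shown in Section $6$ to be non-zero. Section $7$ recalls the argument for type I. In Section $8$ we pass from one non-zero product to arbitrary alternating forms. The two theorems and their consequences are deduced in Section $9$.

\section{The groups and their cohomology}

We write $\A=F_\infty\times \A_f$ for the adeles of $F$, and $[H]=H(F)\backslash H(\A)$ for an $F$-group $H$. Two approximation theorems will be used repeatedly, see [PR].
\begin{itemize}
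\item {\sl Strong approximation}: $G(F)G(F_v)$ is dense in $G(\A)$ whenever $G(F_v)$ is not compact. In particular $G(F)$ is dense in $G(\A_f)$.
\item {\sl Real approximation}: $H(F)$ is dense in $H(F_\infty)$ for every connected linear group $H$.
\end{itemize}

\subsection{The cohomology of the tower}
A congruence subgroup is a group $G(F)\cap K$ with $K\subset G(\A_f)$ compact and open. Fix a torsion-free one, $\Gamma_0$. For $R=\Q,\R,\C$ put
$$\cH^*_R=\varinjlim_{\Gamma\subset\Gamma_0} H^*(M_\Gamma,R).$$
The transition maps are injective. Define a linear form $\tau:\cH^n_R\rightarrow R$ by
$$\tau(a)=\frac{1}{[\Gamma_0:\Gamma]}\int_{M_\Gamma}a,\qquad a\in H^n(M_\Gamma,R).$$
Let $\cA^*\subset \cH^*_\C$ be the subalgebra generated by $\cH^1_\C$. Sections $3$--$7$ prove that $\tau$ is not zero on $\cA^n$.

\subsection{Skew-Hermitian spaces}
From here to the end of Section $6$ the group $G$ is of type II. Thus we have the following data.
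\begin{itemize}
\item $D$ is a quaternion division algebra over $F$, split at all the real places, with main involution $a\mapsto\bar a$ and reduced trace $\tr$.
\item $V$ is a right $D$-space of rank $m\ge 2$ with a non-degenerate form satisfying
$$\langle xa,yb\rangle=\bar a\langle x,y\rangle b,\qquad \langle y,x\rangle=-\overline{\langle x,y\rangle}.$$
\item $G^\flat$ is the identity component of the isometry group of $V$, and $G\rightarrow G^\flat$ is its simply connected double cover.
\end{itemize}
We put
$$r=m-1,\qquad k=2r=n-1.$$
The form $\tr\langle x,y\rangle$ makes $V$ a symplectic space over $F$.

\subsection{The real places}
For a real place $v$ fix an isomorphism $D_v\simeq M_2(\R)$. By Morita equivalence there is a real quadratic space $Q_v$ of dimension $2m$ such that $V_v$ is the space of rows $x=(x^1,x^2)$ with entries in $Q_v$, and
\begin{equation}\label{morita}
\langle x,y\rangle=\begin{pmatrix}0&1\\-1&0\end{pmatrix}
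\begin{pmatrix}(x^1,y^1)&(x^1,y^2)\\(x^2,y^1)&(x^2,y^2)\end{pmatrix}.
\end{equation}
Then $G^\flat(F_v)=SO(Q_v)$, and $V_v=Q_v\otimes\R^2$ as a symplectic space. Conjugating the chosen isomorphism by a matrix of negative determinant changes the sign of $Q_v$. So we may assume that $Q_{v_1}$ has signature $(n,1)$ and that the other $Q_v$ are positive definite.

We realize $\HH^n$ as a sheet of $\{z\in Q_{v_1}:(z,z)=-1\}$. For $x\in Q_\infty=\prod_v Q_v$ and $z\in\HH^n$ write
$$q(x)=\sum_v (x_v,x_v),\qquad (x,z)=(x_{v_1},z).$$
The quadratic form $q(x)+2(x,z)^2$ is positive definite.

\subsection{The torus $T$}\label{torus}
Choose an orthogonal basis $e_1,\dots,e_m$ of $V$. It decomposes every $Q_v$ into $m$ orthogonal planes. Exactly one plane at $v_1$ is indefinite, and we assume that it corresponds to $e_m$. Put
$$V'=e_1D\oplus\dots\oplus e_rD,\qquad L=e_mD,\qquad \delta=\langle e_m,e_m\rangle,\qquad E=F(\delta).$$
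Since $\bar\delta=-\delta\neq0$, the field $E$ is quadratic over $F$. Let $T$ be its torus of elements of norm one. It acts on $L$ by $e_ma\mapsto e_mta$ and trivially on $V'$. This identifies $T$ with the pointwise stabilizer of $V'$ in $G^\flat$. The group $T(F_{v_1})$ is $\R^\times$, and $T(F_v)$ is a circle at the other real places.

The preimage of $T$ in $G$ is a form of $Spin(2)$, that is, a one-dimensional torus covering $T$ twice. Hence it is the image of an embedding
$$j:T\hookrightarrow G$$
such that $j(t)$ acts on $V$ as $t^2$.

\section{Theta one-forms}

\subsection{The Weil representation}
Fix a non-trivial character of $F\backslash\A$. For a symplectic space $\mathbb V$ over $F$ let $\cS=\cS_\infty\otimes\cS_f$ be the corresponding smooth irreducible representation of the adelic Heisenberg group. We say that an operator {\sl implements} $h\in Sp(\mathbb V)$ if conjugation by it induces $h$ on the Heisenberg group. It is determined by $h$ up to a scalar. We recall the following facts, see [W].
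\begin{enumerate}
\item There is a non-zero continuous functional $\Theta$ on $\cS$, unique up to a scalar, which is invariant under the rational points of the Heisenberg group.
\item For an orthogonal sum, both $\cS$ and $\Theta$ are tensor products, completed at infinity.
\item For a polarization $\mathbb V=\mathbb X\oplus \mathbb X'$ over $F$ one can take $\cS=S(\mathbb X(\A))$ and $\Theta(\phi)=\sum_{x\in \mathbb X(F)}\phi(x)$.
\item Every element of $Sp(\mathbb V)(F)$ is implemented by a unitary operator $A\otimes B$ on $\cS_\infty\otimes\cS_f$ which preserves $\Theta$.
\end{enumerate}

\begin{Lem}\label{theta:nonzero}
For every non-zero $\phi\in\cS_\infty$ there is $\xi\in\cS_f$ with $\Theta(\phi\otimes\xi)\neq0$.
\end{Lem}

\begin{proof}
The vectors $\phi$ such that $\Theta(\phi\otimes\cS_f)=0$ form a proper closed subspace. It is stable under the rational points of the Heisenberg group, and hence by density under the real points. It is zero because $\cS_\infty$ is topologically irreducible.
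\end{proof}

Now take $\mathbb V=V$. Right multiplication makes $V$ an $E$-space, and the $E$-component of $\langle\, ,\rangle$ is a skew-Hermitian form over $E$ with the same underlying symplectic form. So $G^\flat$ lies in a unitary group. By [GR, Proposition 3.1.1] the metaplectic cover splits over an adelic unitary group, compatibly with the rational points. We obtain a smooth representation $\omega$ of $G^\flat(\A)$ on $\cS$ for which $\Theta$ is $G^\flat(F)$-invariant, and we pull it back to $G(\A)$.

At infinity we use the Schr\"odinger model $\cS_\infty=S(Q_\infty)$. The group $G(F_\infty)$ is connected and semisimple, so it has no non-trivial characters. Therefore
$$\omega(g)\phi(x)=\phi(g^{-1}x),\qquad g\in G(F_\infty).$$

\subsection{The forms $\theta(\xi)$}
For $x\in Q_\infty$ consider the Kudla--Millson form [KM]
$$\varphi(x)=e^{-\pi q(x)-2\pi(x,z)^2}\,d(x,z).$$
This is a closed one-form on $\HH^n$ with values in $S(Q_\infty)$, and $g^*\varphi=\omega(g)\varphi$ for $g\in G(F_\infty)$. For $\xi\in\cS_f$ define the closed one-form
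$$\theta(\xi)=\Theta(\varphi\otimes\xi).$$
The invariance of $\Theta$ gives
\begin{equation}\label{equivariance}
\gamma^*\theta(\xi)=\theta(\omega(\gamma_f)^{-1}\xi),\qquad \gamma\in G(F),
\end{equation}
where $\gamma_f$ is the image of $\gamma$ in $G(\A_f)$. In particular $\theta(\xi)$ is invariant under a congruence subgroup and has a class in $\cH^1_\C$.

\section{Products of $n-1$ theta one-forms}

An element $x\in V^r$ has a Gram matrix $\langle x,x\rangle\in M_r(D)$. Its image in $V_\infty^r=Q_\infty^k$ will be written $(x^1,\dots,x^k)$. Put
$$p_x:\HH^n\rightarrow\R^k,\quad p_x(z)=\bigl((x^1,z),\dots,(x^k,z)\bigr),\qquad
\nu=e^{-2\pi|y|^2}dy_1\wedge\dots\wedge dy_k.$$
Then
\begin{equation}\label{Phi}
\Phi(x):=\varphi(x^1)\wedge\dots\wedge\varphi(x^k)=e^{-\pi\sum_i q(x^i)}\,p_x^*\nu
\end{equation}
is a closed $k$-form with values in $S(Q_\infty^k)$. For $\beta\in M_r(D)$ and $\mu\in S(V(\A_f)^r)$ define
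$$\eta(\beta,\mu)=\sum_{x\in V^r,\ \langle x,x\rangle=\beta}\mu(x)\,p_x^*\nu.$$
The exponential factor in (\ref{Phi}) depends only on $\langle x,x\rangle$. So, up to a constant, this is part of a theta series, and it converges absolutely and locally uniformly with all its derivatives. It is a closed form, invariant under any congruence subgroup which fixes $\mu$.

\begin{Prop}\label{products}
The class of $\eta(\beta,\mu)$ belongs to $\cA^{n-1}$.
\end{Prop}

\begin{proof}
Let $W=D^k$ be the left $D$-space with the Hermitian form $h(w,w')=\sum_i w_i\bar w_i'$. The space $V\otimes_DW$, with the symplectic form
$$(x\otimes w,\,x'\otimes w')\mapsto\tr\bigl(\langle x,x'\rangle h(w',w)\bigr),$$
is the orthogonal sum of $k$ copies of $V$. This gives a first model
$$S(Q_\infty^k)\otimes\cS_f^{\otimes k}$$
of its Heisenberg representation, with the functional $\Theta^{\otimes k}$.

Since $D$ splits at the real places, $-1$ is a reduced norm by the Hasse--Schilling theorem. Hence $D^2$ is a hyperbolic plane, and $W=Y\oplus Y'$ with $Y,Y'$ isotropic of rank $r$. A basis of $Y$ identifies $V\otimes_DY$ with $V^r$. This gives a second model
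$$S(Q_\infty^k)\otimes S(V(\A_f)^r),$$
with the functional $\Theta_Y$ of summation over $V^r$. There is an isomorphism $\iota_\infty\otimes\iota_f$ from the second model to the first such that
$$\Theta^{\otimes k}\circ(\iota_\infty\otimes\iota_f)=\Theta_Y,$$
and we may take $\iota_\infty$ unitary.

Let $\cM$ be the group of unitary operators which implement the elements of $U(W)(F_\infty)$ in the second model. It is an extension of $U(W)(F_\infty)$ by the circle and acts continuously on $S(Q_\infty^k)$. It commutes with the linear action of $G(F_\infty)$, since a commutator would define a character of that group.

We claim that $\iota_\infty\in\cM$. At a real place one has $(V\otimes_DW)_v=Q_v\otimes P_v$, where $P_v$ is a symplectic space of dimension $2k$ and $U(W)(F_v)=Sp(P_v)$. Each of our two models is the Schr\"odinger model attached to a symplectic basis of $P_v$. The operator $\iota_\infty$ implements the element of $\prod_vSp(P_v)$ which relates these bases. This proves the claim.

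For $A\in\cM$ put
$$\vartheta(A,\mu)=\Theta_Y(A\Phi\otimes\mu)=\sum_{x\in V^r}\mu(x)(A\Phi)(x).$$
If $\Gamma\subset\Gamma_0$ fixes $\mu$, this is a closed $k$-form on $M_\Gamma$ which depends continuously on $A$. Let $\cM_0$ be the set of those $A$ for which its class lies in $\cA^k$ for every $\mu$. This set has three properties.
\begin{enumerate}
\item It is closed, because $\cA^k\cap H^k(M_\Gamma,\C)$ is a subspace of a finite-dimensional space.
\item It contains $\iota_\infty^{-1}$, because $\vartheta(\iota_\infty^{-1},\mu)=\Theta^{\otimes k}(\Phi\otimes\iota_f\mu)$ is a finite sum of forms $\theta(\xi_1)\wedge\dots\wedge\theta(\xi_k)$.
\item It is stable under left multiplication by the preimage of $U(W)(F)$ in $\cM$. Indeed, for $A'$ in this preimage there is an operator $B'$ such that $A'\otimes B'$ preserves $\Theta_Y$, and so $\vartheta(A'A,\mu)=\vartheta(A,B'^{-1}\mu)$.
\end{enumerate}
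The group $U(W)$ is connected, so this preimage is dense by real approximation. Hence $\cM_0=\cM$.

Let $g_v(x)$ be the Gram matrix of $x^1_v,\dots,x^k_v$. For every collection $b=(b_v)$ of real symmetric $k\times k$ matrices, $\cM$ contains the operator of multiplication by
$$\psi_b(x)=\exp\Bigl(2\pi i\sum_v\operatorname{trace}\bigl(b_vg_v(x)\bigr)\Bigr),$$
which comes from the Siegel unipotent subgroup. Thus the class of $\sum_x\mu(x)\psi_b(x)\Phi(x)$ lies in $\cA^k$ for all $b$.

By (\ref{morita}), the collection $(g_v(x))$ and the matrix $\langle x,x\rangle$ determine each other. We may assume that $\beta=\langle x_0,x_0\rangle$ for some $x_0$. Multiply the last series by $\overline{\psi_b(x_0)}$, average over a ball in the space of $b$, and let the radius tend to infinity. By dominated convergence the averages tend uniformly on $M_\Gamma$ to
$$\sum_{\langle x,x\rangle=\beta}\mu(x)\Phi(x).$$
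So the class of this form lies in $\cA^k$. By (\ref{Phi}) it is a positive multiple of $\eta(\beta,\mu)$.
\end{proof}

\section{Unfolding}

From now on let $e=(e_1,\dots,e_r)\in V^r$ and $\beta=\langle e,e\rangle$. Let $\Omega\subset V^r$ be the closed $F$-subvariety $\langle x,x\rangle=\beta$. Over $\bar F$ it consists of the $k$-frames with a given non-degenerate Gram matrix in a quadratic space of dimension $k+2$. By Witt's theorem
$$\Omega=G/j(T).$$

\subsection{Closed geodesics}
For $x\in\Omega(F)$ the vectors $x^i_{v_1}$ span a positive definite subspace whose complement has signature $(1,1)$. The fibres of $p_x$ are branches of hyperbolas, and they are the orbits of the stabilizer $G_x(F_{v_1})$. The fibre
$$c_x=p_x^{-1}(0)$$
is a geodesic. The orientations of $\HH^n$ and $\R^k$ orient the fibres, compatibly with the action of $G(F)$.

The torus $G_x$ is anisotropic, so $\Gamma_x=\Gamma\cap G_x(F)$ is cocompact in $G_x(F_\infty)$. Hence $p_x$ makes $\Gamma_x\backslash\HH^n$ a circle bundle over $\R^k$.

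\begin{Lem}\label{unfold}
Suppose that $\Gamma\subset\Gamma_0$ fixes $\mu$, and let $\alpha$ be a closed one-form on $M_\Gamma$. Then
$$\int_{M_\Gamma}\eta(\beta,\mu)\wedge\alpha=\Bigl(\int_{\R^k}\nu\Bigr)\sum_{x\in\Gamma\backslash\Omega(F)}\mu(x)\int_{\Gamma_x\backslash c_x}\alpha.$$
\end{Lem}

\begin{proof}
The series for $\eta$ converges absolutely and uniformly on the compact manifold $M_\Gamma$. So the left hand side equals
$$\sum_{x\in\Gamma\backslash\Omega(F)}\mu(x)\int_{\Gamma_x\backslash\HH^n}p_x^*\nu\wedge\alpha.$$
Integrate first along the fibres of $p_x$. Since $\alpha$ is closed, its integral is the same on all of them.
\end{proof}

\subsection{A packet of geodesics}
Let $K\subset G(\A_f)$ be compact and open, with $\Gamma=G(F)\cap K\subset\Gamma_0$. Put $K_T=j^{-1}(K)$.

\begin{Lem}\label{packet}
\begin{enumerate}
\item There is a $K$-invariant function $\mu_K\in S(V(\A_f)^r)$ whose restriction to $\Omega(\A_f)$ is the characteristic function of $Ke$.
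\item For $t\in T(\A_f)$ choose $\gamma\in G(F)$ with $\gamma_f\in j(t)K$. Then $t\mapsto\gamma^{-1}e$ defines a bijection
$$T(F)\backslash T(\A_f)/K_T\longrightarrow\Gamma\backslash(\Omega(F)\cap Ke).$$
\end{enumerate}
\end{Lem}

\begin{proof}
The orbit map $G\rightarrow\Omega$ is smooth with connected stabilizer. By the implicit function theorem, Lang's theorem and Hensel's lemma it is open on $\A_f$-points. So $Ke$ is compact and open in $\Omega(\A_f)$, and it is the intersection of $\Omega(\A_f)$ with a compact open subset of $V(\A_f)^r$. Average the characteristic function of that subset over $K$. This proves $(1)$.

The $G(F)$-orbit of a point $x\in\Omega(F)\cap Ke$ is determined by a class in
$$H^1(F,T)=F^\times/\Nm_{E/F}E^\times,$$
and this class is trivial at the finite places. At a real place $O(Q_v)$ acts transitively on $\Omega(F_v)$. The stabilizer, which is $O(2)$ or $O(1,1)$, meets all the components of $O(Q_v)$. So $G(F_v)$ is also transitive and the class is trivial at $v$. By the Hasse norm theorem it is trivial, that is, $x=\gamma^{-1}e$ with $\gamma\in G(F)$.

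The condition $\gamma^{-1}e\in Ke$ means that $\gamma_f\in j(T(\A_f))K$. Therefore
$$\Gamma\backslash(\Omega(F)\cap Ke)\simeq j(T(F))\backslash\{\gamma\in G(F):\gamma_f\in j(T(\A_f))K\}/\Gamma.$$
Now $(2)$ follows, since $G(F)/\Gamma=G(\A_f)/K$ by strong approximation.
\end{proof}

Fix $z_0\in c_e$ and let $X$ be the positive unit tangent vector to $c_e$ at $z_0$. Denote by $\varphi_X\in S(Q_\infty)$ the value of $\varphi$ on $X$. For $\xi\in\cS_f$ define
$$P(\xi)=\int_{[T]}\Theta\bigl(\omega(t^2)(\varphi_X\otimes\xi)\bigr)\,dt.$$

\begin{Prop}\label{period}
If $K$ fixes $\xi$, then there is a constant $c_K>0$ such that
$$\int_{M_\Gamma}\eta(\beta,\mu_K)\wedge\theta(\xi)=c_K\,P(\xi).$$
\end{Prop}

\begin{proof}
Put $\Delta=T(F)\cap K_T$. Let $x=\gamma^{-1}e$ correspond to $t\in T(\A_f)$ as in Lemma \ref{packet}. Then $\gamma c_x=c_e$ and $\gamma\Gamma_x\gamma^{-1}=j(\Delta)$. By (\ref{equivariance}),
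$$\int_{\Gamma_x\backslash c_x}\theta(\xi)=\int_{j(\Delta)\backslash c_e}\theta(\omega(j(t))\xi).$$
The group $j(T(F_\infty))$ acts transitively on $c_e$ by translations, with compact kernel. Since $g^*\varphi=\omega(g)\varphi$, the last integral equals
$$\int_{\Delta\backslash T(F_\infty)}\Theta\bigl(\omega(j(t_\infty))\varphi_X\otimes\omega(j(t))\xi\bigr)\,dt_\infty$$
up to a positive factor independent of $t$. Summing over $t\in T(F)\backslash T(\A_f)/K_T$ gives a positive multiple of $P(\xi)$, because $j(t)$ acts as $t^2$. It remains to apply Lemma \ref{unfold}.
\end{proof}

\section{Non-vanishing of the torus integral}

\subsection{The dual pair $U(1)\times U(2)$}
Identify $L$ with $D$ and regard it as an $E$-plane through left multiplication. Its symplectic form is
$$\tr(\bar a\delta b)=\tr_{E/F}\bigl(\delta\cdot\operatorname{pr}_E(b\bar a)\bigr),$$
where $\operatorname{pr}_E$ is the orthogonal projection of $D$ onto $E$. The form $\operatorname{pr}_E(b\bar a)$ is Hermitian, and its value at $a=b$ is the reduced norm. So it is anisotropic over $F$, and it is anisotropic over $F_v$ exactly when $D_v$ is a division algebra. Let $U_L$ be its unitary group. Then $(T,U_L)$ is a dual pair in $Sp(L)$.

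The decomposition $V=V'\oplus L$ gives $\cS=\cS'\otimes\cS_L$ and $\Theta=\Theta'\otimes\Theta_L$. The group $T(\A)$ acts on the second factor only. This action differs from the one in a standard Weil representation of $T(\A)\times U_L(\A)$ by a unitary character. The character is trivial on $T(F)$, since both actions preserve $\Theta_L$. We twist the standard representation by it and denote the result by $\omega_L=\otimes_v\omega_{L,v}$.

Correspondingly $\varphi_X=\varphi'\otimes\varphi_L$, where $\varphi'$ is a Gaussian. The components of $\varphi_L$ at the places $v\neq v_1$ are the standard Gaussians, and
\begin{equation}\label{phiL}
\varphi_{L,v_1}(aX+bz_0)=a\,e^{-\pi(a^2+b^2)}.
\end{equation}

For a character $\chi$ of $[T]$ and a factorizable vector $\phi\in\cS_L$ put
$$I(h;\phi,\chi)=\int_{[T]}\Theta_L(\omega_L(t,h)\phi)\overline{\chi(t)}\,dt,\qquad
Z_v=\int_{T(F_v)}(\omega_{L,v}(t)\phi_v,\phi_v)\overline{\chi_v(t)}\,dt.$$
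We need the Rallis inner product formula in the following form. It is [GQT, Theorem 1.2] for a line and an anisotropic plane, and it rests in this range on the Siegel--Weil formula of [I].

\begin{Thm}\label{rallis}
Suppose that $\chi_v$ occurs in $\omega_{L,v}$ for every $v$. Then, for every sufficiently large finite set of places $\Sigma$,
$$\int_{[U_L]}|I(h;\phi,\chi)|^2\,dh=c\cdot\frac{L^\Sigma(1,\chi_E)}{L^\Sigma(2,\epsilon_{E/F})}\prod_{v\in\Sigma}Z_v.$$
Here $c>0$, $\epsilon_{E/F}$ is the quadratic character of $E/F$, and $\chi_E$ is a unitary Hecke character of $E$ whose $L$-function is holomorphic at $1$.
\end{Thm}

Hecke $L$-functions do not vanish at $1$. So $I(\cdot\,;\phi,\chi)$ is non-zero as soon as all the $Z_v$ are.

\subsection{The local integrals}
The integral $P(\xi)$ involves only squares in $T$, so we need a character which is trivial on squares.

\begin{Lem}\label{local}
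There exist a character $\chi$ of $[T]$ with $\chi^2=1$ and a factorizable vector $\phi=\varphi_L\otimes\phi_f$ such that, for every $v$, the character $\chi_v$ occurs in $\omega_{L,v}$ and $Z_v\neq0$.
\end{Lem}

\begin{proof}
Note that $Z_v\neq 0$ implies that $\chi_v$ occurs. We first find the local conditions on a character with $\chi^2=1$.

Let $v\neq v_1$ be real. Every element of $T(F_v)$ is a square, so $\chi_v=1$. For the same reason $T(F_v)$ lies in the image of $G(F_v)$ and acts linearly. It fixes the Gaussian, and $Z_v>0$.

Let $v=v_1$. The element $-1$ acts by a multiple of $\phi(x)\mapsto\phi(-x)$. So it multiplies the function (\ref{phiL}) by a sign $\varepsilon$. The positive elements are squares and act linearly. In the coordinates $u,w=(a\pm b)/\sqrt2$, the matrix coefficient at $t>0$ is
$$\frac12\int_{\R^2}(tu+t^{-1}w)(u+w)\,e^{-\pi(1+t^2)u^2-\pi(1+t^{-2})w^2}\,du\,dw.$$
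This is positive, since the terms containing $uw$ integrate to zero. Hence $Z_{v_1}>0$ if $\chi_{v_1}(-1)=\varepsilon$.

Let $v$ be finite and split in $E$. Up to a unitary character, $T(F_v)=F_v^\times$ acts on $S(F_v^2)$ by $\phi(x)\mapsto|t|\phi(tx)$. For any $\chi_v$, the characteristic function of a small neighbourhood of a non-zero vector gives $Z_v>0$.

Let $v$ be finite and not split in $E$. Then $T(F_v)$ is compact, and if $\chi_v$ occurs we take for $\phi_v$ an eigenvector. If $D_v$ is split, the Hermitian plane is hyperbolic. Up to a character, $T(F_v)$ then acts on $S(E_v)$ through multiplication on $E_v$, so all characters occur. If $D_v$ is a division algebra, at most one character fails to occur. Indeed, by the conservation relation [SZ] the first occurrence dimensions of a character of $U(1)$ in the two even-dimensional Witt towers add up to $4$. A character which does not occur for the anisotropic plane is therefore the unique character which occurs for the zero space.

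Thus we have to prescribe $\chi_{v_1}(-1)$, and to avoid at most one character at each of the finitely many places where $D$ ramifies. For $c\in F^\times$ define, using the Hilbert symbols,
$$\chi^c(y/\bar y)=\prod_v(c,\Nm_{E/F}y_v)_v,\qquad y\in\A_E^\times.$$
By Hilbert's Theorem 90 and the product formula this is a character of $[T]$, and its square is trivial. The value $\chi^c_{v_1}(-1)$ is the sign of $c$ at $v_1$. At a place where $D$ ramifies, $\chi^c_v$ is trivial exactly when the square class of $c$ is that of $1$ or of $\delta^2$. There are at least four square classes, so $\chi_v^c$ can be made trivial or non-trivial as we wish.

Weak approximation now gives a suitable $c$. At almost all places we take the unramified vector, for which $Z_v$ is the non-zero Euler factor of the quotient in Theorem \ref{rallis}.
\end{proof}

\subsection{The global integral}

\begin{Prop}\label{nonvanishing}
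There exists $\xi\in\cS_f$ such that $P(\xi)\neq0$.
\end{Prop}

\begin{proof}
Take $\chi$ and $\phi$ from Lemma \ref{local}. By Theorem \ref{rallis} the continuous function $I(\cdot\,;\phi,\chi)$ on $[U_L]$ is not zero. By real approximation it is non-zero at some $h\in U_L(\A_f)$. Lemma \ref{theta:nonzero} gives $\xi'$ with $\Theta'(\varphi'\otimes\xi')\neq0$. Put
$$\xi_0=\xi'\otimes\omega_L(h)\phi_f,\qquad f(t)=\Theta\bigl(\omega(t)(\varphi_X\otimes\xi_0)\bigr).$$
Then $\int_{[T]}f\chi\neq0$. Since $\chi(t^2)=1$,
$$\int_{[T]}\chi(u)\Bigl(\int_{[T]}f(t^2u)\,dt\Bigr)du=\operatorname{vol}([T])\int_{[T]}f\chi\neq0.$$
So the inner integral is a non-zero continuous function of $u\in[T]$. By real approximation it is non-zero at some $u\in T(\A_f)$, where its value is $P(\omega(u)\xi_0)$.
\end{proof}

\begin{Cor}\label{typeII}
If $G$ is of type II, then $\tau$ is not zero on $\cA^n$.
\end{Cor}

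\begin{proof}
Take $\xi$ as above and a small $K$ which fixes it. The class of $\eta(\beta,\mu_K)\wedge\theta(\xi)$ lies in $\cA^n$ by Proposition \ref{products}. Its integral is not zero by Proposition \ref{period}.
\end{proof}

\section{Groups of type I}

For completeness we recall how the method of [MR] gives the same statement for type I.

\begin{Prop}\label{typeI}
If $G$ is of type I, then $\tau$ is not zero on $\cA^n$.
\end{Prop}

\begin{proof}
Write $G=Spin(Q)$. Choose an orthogonal basis $e_0,\dots,e_n$ of $Q$ such that all the $(e_i,e_i)$ lie in the ring of integers $\mathcal O$ and $(e_0,e_0)$ is negative at $v_1$. Put $\Lambda=\bigoplus\mathcal Oe_i$. For an integer $N>0$ and $1\le i\le n$ let
$$\Omega_i=\{x\in e_i+N\Lambda:(x,x)=(e_i,e_i)\}.$$
Let $\Gamma\subset\Gamma_0$ be a congruence subgroup preserving these sets. The hyperplanes $x^\perp$, $x\in\Omega_i$, cooriented by $x$, form a locally finite family. They define a class $a_i\in H^1(M_\Gamma,\Z)$.

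Suppose that the hyperplanes of $x_1\in\Omega_1,\dots,x_n\in\Omega_n$ have a common point. Then the $x_i$ span a definite subspace at every real place. By the Cauchy--Schwarz inequality all the conjugates of $(x_i,x_l)$ are bounded independently of $N$. For $i\neq l$ this number lies in $N\mathcal O$, so it is zero if $N$ is large. Hence the intersection is transverse, and $x_i=\gamma e_i$ for a unique $\gamma\in SO(Q)(F)$.

The vector $\gamma e_0$ is a fixed multiple of the vector product of $x_1,\dots,x_n$. So $\gamma$ lies in any given compact open subgroup $K'\subset SO(Q)(\A_f)$ once $N$ is sufficiently divisible.

The spinor norms of the elements of $SO(Q)(F)\cap K'$ have even valuation outside a fixed finite set of places. They therefore form a finite subgroup of $F^\times/(F^\times)^2$. For each non-trivial element of this subgroup choose a finite place where it is not a square, and shrink $K'$ so that the spinor norm is trivial on $K'$ at these places. For this $K'$ every $\gamma$ as above comes from $G(F)$. It then preserves $\HH^n$ and its orientation.

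Thus all the intersections have the same sign. There is at least one, given by $x_i=e_i$. Hence $\tau(a_1\cdots a_n)\neq0$.
\end{proof}

\section{Realization of alternating forms}

In this section $G$ is of type I or II. Since $\cH^*_\C=\cH^*_\Q\otimes\C$, Corollary \ref{typeII} and Proposition \ref{typeI} provide classes with
\begin{equation}\label{block}
\alpha_1,\dots,\alpha_n\in\cH^1_\Q,\qquad\tau(\alpha_1\cdots\alpha_n)=1.
\end{equation}
We view $\tau$ as an alternating $n$-form on $\cH^1_\Q$. For $B\ge1$ let $\sigma_B$ be the alternating $n$-form on $(\Q^n)^B$ which is the sum of the determinants of the $B$ blocks.

\subsection{Hecke translates}
We approximate $\sigma_B$ using Hecke translates of (\ref{block}). For the use of such translates in the study of cup products see [V] and [BC1].

By strong approximation $M_\Gamma=G(F)\backslash G(\A)/K_\infty K$, where $K_\infty$ is a maximal compact subgroup of $G(F_\infty)$. So an $i$-form on $M_\Gamma$ is a $K_\infty$-equivariant, $K$-invariant function on $[G]$ with values in $\bigwedge^i\R^n$. Right translation defines an action of $G(\A_f)$ on the algebra $\cH^*_\R$ which preserves $\tau$.

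Fix a finite place $w$ such that $G$ is isotropic and almost simple over $F_w$. For $n\neq3$ almost every place will do. For $n=3$ almost every place inert in the discriminant field will do.

\begin{Lem}\label{mixing}
Let $a\in\cH^i_\R$ and $b\in\cH^{n-i}_\R$ with $0<i<n$. Then $\tau(ga\cdot b)\rightarrow0$ as $g\rightarrow\infty$ in $G(F_w)$.
\end{Lem}

\begin{proof}
Represent $a$ and $b$ by closed forms. The mean value of $a$ over $[G]$ is an $SO(n)$-invariant vector of $\bigwedge^i\R^n$, and hence is zero. So $\tau(ga\cdot b)$ is a finite sum of matrix coefficients of the space of functions of mean zero in $L^2([G])$. By strong approximation this space has no non-zero $G(F_w)$-invariant vector. Its matrix coefficients then tend to zero by the Howe--Moore theorem [HM].
\end{proof}

\begin{Prop}\label{approximation}
For every $B$ there are linear maps $\lambda:(\Q^n)^B\rightarrow\cH^1_\Q$ for which $\lambda^*\tau$ is arbitrarily close to $\sigma_B$.
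\end{Prop}

\begin{proof}
Send the basis of the $l$-th block to $g_l\alpha_1,\dots,g_l\alpha_n$, with $g_l\in G(F_w)$. The value of $\tau$ on each block is $1$.

Choose $g_1,g_2,\dots$ in turn. Consider a product of $n$ basis vectors which involves at least two blocks, the last of them being the $l$-th. Up to sign it has the form $g_la\cdot b$, where $a$ and $b$ have positive degrees and $b$ depends only on $g_1,\dots,g_{l-1}$. By Lemma \ref{mixing} we can choose $g_l$ so that $\tau$ is as small as we wish on these finitely many products.

All the classes obtained lie in one space $H^1(M_\Gamma,\R)$, where they can be approximated by rational classes.
\end{proof}

\subsection{From approximate to exact values}

\begin{Lem}\label{algebra}
Let $\Psi$ be an alternating $n$-form on $\Q^s$, $s\ge n$. There is a $B$ with the following property: for every rational alternating $n$-form $\sigma$ on $(\Q^n)^B$ which is sufficiently close to $\sigma_B$, the form $\Psi$ is the pullback of $\sigma$ by a $\Q$-linear map.
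\end{Lem}

\begin{proof}
Below, $I$ and $J$ denote subsets of $\{1,\dots,s\}$ of cardinalities $n$ and $n-1$. For vectors $u_1,\dots,u_s$ write $u_I$ and $u_J$ for the corresponding tuples in increasing order. Let $\Psi_I$ be the coefficients of $\Psi$.

Take one block for each $I$ and one for each $J$, with standard bases $\epsilon^I_l$ and $\epsilon^J_l$. Define $u_1,\dots,u_s$ by their components.
\begin{itemize}
\item In the block $I=\{i_1<\dots<i_n\}$ the vector $u_{i_1}$ has component $\Psi_I\epsilon^I_1$, and $u_{i_l}$ has component $\epsilon^I_l$ for $l\ge2$.
\item In the block $J=\{i_1<\dots<i_{n-1}\}$ the vector $u_{i_l}$ has component $\epsilon^J_l$.
\item All the other components are zero.
\end{itemize}
Then
$$\sigma_B(u_I)=\Psi_I,\qquad\sigma_B(u_J,\epsilon_n^{J'})=\begin{cases}1&J=J',\\0&J\neq J'.\end{cases}$$

We construct by induction rational vectors $u'_i$ which tend to $u_i$ as $\sigma\rightarrow\sigma_B$. Put $u_i'=u_i$ for $i<n$. For $i\ge n$ put
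$$u_i'=u_i+\sum_{J'\subset\{1,\dots,i-1\}}t_{J'}\,\epsilon_n^{J'}$$
and require that
$$\sigma(u'_J,u'_i)=\Psi_{J\cup\{i\}}\quad\text{for all }J\subset\{1,\dots,i-1\}.$$
This is a square linear system in the $t_{J'}$ with rational coefficients. As $\sigma\rightarrow\sigma_B$, its matrix $\bigl(\sigma(u'_J,\epsilon_n^{J'})\bigr)$ tends to the identity and its constant terms $\Psi_{J\cup\{i\}}-\sigma(u'_J,u_i)$ tend to zero. So it has a rational solution, which tends to zero. After $s$ steps we have $\sigma(u'_I)=\Psi_I$ for every $I$.
\end{proof}

\section{The main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $s\ge n$. The class $\zeta$ is an alternating $n$-form $\Psi$ on $H^1(\T^s,\Z)=\Z^s$. By Proposition \ref{approximation} and Lemma \ref{algebra} there are $a_1,\dots,a_s\in\cH^1_\Q$ such that
$$\tau(a_{i_1}\cdots a_{i_n})=\Psi_{\{i_1,\dots,i_n\}},\qquad i_1<\dots<i_n.$$
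Choose $\Gamma\subset\Gamma_0$ and an integer $N>0$ such that all the $Na_i$ lie in $H^1(M_\Gamma,\Z)$. These classes define a map $f:M_\Gamma\rightarrow\T^s$, and
\[f_*[M_\Gamma]=N^n\,[\Gamma_0:\Gamma]\,\zeta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
A map of non-zero degree is injective on rational cohomology, so $(1)$ implies $(2)$. The implication from $(2)$ to $(3)$ is the vanishing theorem of [BC2] quoted in the introduction. Theorem \ref{main} with $s=n$ shows that $(3)$ implies $(1)$. For the last statement, take a common finite cover of the given manifold and a manifold $M_\Gamma$ which dominates $\T^n$.
\end{proof}

The torus can be replaced by more general targets.

\begin{Cor}
Let $G$ be of type I or II, and let $Y$ be a path-connected topological group. For every class in $H_n(Y,\Z)$, a positive multiple of it is the image of the fundamental class of some $M_\Gamma$.
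\end{Cor}

\begin{proof}
The Pontryagin algebra $H_*(Y,\Q)$ is generated by spherical classes [MM, Appendix], and a product of spheres is dominated by a torus. So a positive multiple of the given class is an integral combination of classes $(f_i)_*[\T^n]$, for some maps $f_1,\dots,f_l:\T^n\rightarrow Y$. Multiplication in $Y$ combines these maps into one map $\T^{nl}\rightarrow Y$. Its restriction to the $i$-th coordinate torus is homotopic to $f_i$. So our multiple comes from $H_n(\T^{nl},\Z)$, and Theorem \ref{main} applies.
\end{proof}

Finally, all the partial products in (\ref{block}) are non-zero. This gives the following statement.

\begin{Cor}
Let $G$ be of type I or II. For every sufficiently small congruence subgroup $\Gamma$, the cup product
$$H^i(M_\Gamma,\Q)\otimes H^j(M_\Gamma,\Q)\rightarrow H^{i+j}(M_\Gamma,\Q)$$
is non-zero for all $i,j\ge0$ with $i+j\le n$.
\end{Cor}

In particular we recover the positivity of all the Betti numbers, proved in [BC1], without using Arthur's classification.

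\end{document}
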